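\documentclass[11pt]{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\mm}{\mathbf m}
\newcommand{\xx}{\mathbf x}
\newcommand{\yy}{\mathbf y}
\newcommand{\KB}{\mathbf K}
\newcommand{\XB}{\mathbf X}
\newcommand{\CB}{\mathbf C}
\newcommand{\TC}{\mathcal T}
\newcommand{\JC}{\mathcal J}
\newcommand{\OC}{\mathcal O}
\newcommand{\mg}{\mathfrak m}
\newcommand{\pg}{\mathfrak p}
\newcommand{\ag}{\mathfrak a}
\newcommand{\FT}{\mathrm{FT}}
\newcommand{\FH}{\mathrm{FH}}
\newcommand{\HHH}{\mathrm{HHH}}
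\newcommand{\HY}{\mathrm{HY}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\rev}{\mathrm{rev}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Cone}{Cone}

\begin{document}

\title{Khovanov--Rozansky homology of nested full twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $(n,nm+1)$ torus knots are among the closures of the braids $X_n\FT_2^{m_2}\cdots\FT_n^{m_n}$, where $X_n$ is a Coxeter braid and $\FT_k$ is the full twist on $k$ strands. We prove that the triply graded homology of all these knots is even if and only if $n\le 5$. For $n\le5$, and for a four-parameter family on any number of strands, we compute it by a recursion. On six strands the homology can grow faster than its Euler characteristic. The same geometry produces algebraic links with odd homology and disproves the Goresky--Kottwitz--MacPherson purity conjecture for $\GL_6$. We also disprove Negu\c{t}'s positivity conjecture for generalized $q,t$-Catalan numbers.
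\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{Hog17}, Hogancamp computed the Khovanov--Rozansky homology $\HHH$ \cite{KR08} of the $(n,nm+1)$ torus knot. It is \emph{even}, meaning that it vanishes in odd homological degrees, and its Poincar\'e series is
\[
\frac1{1-q}\sum_k\langle\nabla^me_n,h_ke_{n-k}\rangle a^k .
\]
The method, which goes back to \cite{EH19}, was later extended to all positive torus knots and links \cite{Mel22,HM19} and to the Coxeter knots of triangular partitions \cite{CGHM24}. In each case the answer is even.

A much larger family is singled out in \cite[\S1.1]{Hog17}. For $\mm=(m_2,\dots,m_n)\in\Z_{\ge0}^{n-1}$ put
\[
\beta_\mm=\FT_2^{m_2}\FT_3^{m_3}\cdots\FT_n^{m_n},\qquad X=X_n=\sigma_{n-1}\cdots\sigma_1,
\]
where $\FT_k$ is the full twist on the first $k$ strands. We write $\XB=t^{(1-n)/2}X$ for the normalized Rouquier complex of $X$. Hogancamp asks for a comparison with the formulas which Gorsky, Negu\c{t} and Rasmussen \cite{GNR21} predict for the Poincar\'e series of $\beta_\mm$ and $X\beta_\mm$. Any such formula in the variables $q,t,a$ entails the following.

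\begin{conjecture}\label{conj:even}
The homologies $\HHH(\XB\beta_\mm)$ and $\HHH(\beta_\mm)$ are even for all $n$ and $\mm$.
\end{conjecture}

Turner established evenness for nested twists on three and four strands \cite{Tur23,Tur24}. Our main result settles the conjecture for the knots $X\beta_\mm$ on every number of strands.

\begin{theorem}\label{thm:main}
The homology $\HHH(\XB\beta_\mm)$ is even for all $\mm$ if and only if $n\le5$. More precisely:
\begin{enumerate}
\item For $n\le5$ it is even and torsion free, and Theorem \ref{thm:rec} computes it.
\item For $n=6$ there is $\epsilon>0$ with the following property. For each large $N$ there is $\mm$, with $|m_k-N|\le2$ for all $k$, such that the reduced homology of $X\beta_\mm$ in Hochschild degree zero has rank at least $\epsilon N^6$ in each of the two parities.
\end{enumerate}
\end{theorem}

By the Markov move, the knots in (2) also occur for each $n>6$.

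\subsection{The recursions}
We first recall the series of \cite{Hog17}. Fix $m\ge1$. For a word $v$ in the letters $0,\dots,m$ let $\ell_k(v)=\#\{i: v_i<k\}$. The series $f_v$ are defined by $f_\varnothing=1$ and
\[
f_{0v}=(t^{\ell_m(v)}+a)f_v,\qquad f_{kv}=t^{\ell_k(v)}f_{v(k-1)}\quad(0<k<m),\qquad f_{mv}=f_{v(m-1)}+qf_{vm}.
\]
The series $g_v$ obey the same rules, except that $g_{0mv}=t^{\ell_m(v)}g_{v(m-1)}$.

\begin{theorem}\label{thm:rec}
Let $n\ge3$, $b\ge0$, $c\ge1$ and $m=b+c$. Let $\theta=t$ if $b=0$ and $\theta=1$ otherwise, and put
\begin{align*}
G_1&=g_{m^{n-1},c-1},& G_2&=\theta\, g_{m^{n-2},m-1,c-1},\\
G_2'&=\theta\, g_{m^{n-3},m-1,m,c-1},& G_3&=t\theta^2 g_{m^{n-3},m-1,m-1,c-1}.
\end{align*}
Starting from $\kappa_0=G_2$, $A_{-1}=t^{-1}G_2'$ and $P_{0,0}=G_1$, define
\begin{align}
\kappa_j&=t^{3j-2}G_3+qt\,\kappa_{j-1},\qquad A_j=t^{3j-1}G_3+qt\,A_{j-1},\label{eq:R1}\\
P_{0,j}&=t^{3j-3}G_3+(q+q^2)\kappa_{j-1}+qA_{j-1}+q^3P_{0,j-1},\label{eq:R2}\\
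P_{i,j}&=t^{i-1}\kappa_j+qP_{i-1,j}.\label{eq:R3}
\end{align}
Then for all $i,j\ge0$ the homology of $\XB\,\FT_2^i\FT_3^j\FT_{n-1}^b\FT_n^c$ is even and torsion free, with Poincar\'e series $P_{i,j}/(1-q)$. If $b=0$ and $g$ is replaced by $f$, the same holds for $\FT_2^i\FT_3^j\FT_n^c$.
\end{theorem}

The case $i=j=b=0$ is Hogancamp's computation for torus knots and links.

\begin{example}
Take $n=3$, $b=0$, $c=1$ and set $a=0$. Then $G_1=q^3+q^2t+qt^2+t^3+qt$, $G_2=t^4+qt^2$, $G_2'=t^3$ and $G_3=t^6$. We obtain
\[
P_{0,1}=\sum_{k=0}^6q^kt^{6-k}+\sum_{k=1}^4q^kt^{5-k}+q^2t^2 .
\]
This is the higher Catalan polynomial $C_3^{(2)}(q,t)$, as it must be for the $(3,7)$ torus knot.
\end{example}

\subsection{Algebraic links and affine Springer fibers}
Put $d_j=m_j+\dots+m_n$ for $j\ge2$ and $d_1=d_2$. Strands $i<j$ of $\beta_\mm$ have linking number $d_j$. Suppose $m_n\ge1$, choose distinct $\zeta_j\in\C^\times$, and let $\gamma_\mm=\mathrm{diag}(\zeta_jz^{d_j})\in\mathfrak{gl}_n(\C[[z]])$. The closure of $\beta_\mm$ is the link of the plane curve singularity $\det(w-\gamma_\mm)=0$. Let $\Sp_\mm$ be the affine Springer fiber of $\gamma_\mm$ in the affine Grassmannian. Finally, let
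\[
S=\C[x_1,\dots,x_n,y_1,\dots,y_n],\qquad \pg_{ij}=(x_i-x_j,y_i-y_j),\qquad \JC_\mm=\bigcap_{i<j}\pg_{ij}^{\,d_j}\subset S.
\]

\begin{theorem}\label{thm:links}
There is $N_0$ such that the following hold whenever $n\ge6$, $m_n\ge1$, and $m_2,m_3,m_4,m_5,d_6\ge N_0$.
\begin{enumerate}
\item The ideal $\JC_\mm$ is not flat over $\C[\yy]$.
\item The homology $\HHH(\beta_\mm)$ is nonzero in both parities, already in Hochschild degree zero.
\item The space $\Sp_\mm$ is not equivariantly formal for the diagonal torus. Hence its homology is neither even nor pure.
\end{enumerate}
\end{theorem}

Part (3) disproves the purity conjecture of Goresky, Kottwitz and MacPherson \cite{GKM04}, which holds for equivalued elements \cite{GKM06} and for unramified elements in $\GL_4$ \cite{Che14}. Part (1) disproves the extension of Haiman's freeness theorem \cite{Hai01} conjectured in \cite[\S1.2]{Tur23}.

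\subsection{Relation to Hilbert schemes and Catalan numbers}
All of our counterexamples come from components of the punctual flag Hilbert scheme whose dimension is larger than expected. That such components exist was pointed out in \cite[\S2]{GNR21}, where one example is credited to Grojnowski. What is new here is that they are detected by link homology and by affine Springer fibers. Our results concern the numerical predictions of \cite{GNR21}, and they are consistent with the categorical conjectures of that paper.

The predicted Poincar\'e polynomial of the reduced homology of $\XB\beta_\mm$ at $a=0$ is the generalized $q,t$-Catalan number $F(d_2,\dots,d_n)$, recalled in \S\ref{sec:catalan}. Negu\c{t} conjectured that it has nonnegative coefficients when $d_2\ge\dots\ge d_n\ge0$; see \cite[Conjecture 1.3]{GHSR20}.

\begin{theorem}\label{thm:negative}
For all large $N$, the polynomial $F(6N,5N,4N,3N,2N,N)$ has a negative coefficient.
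\end{theorem}

\subsection{Outline of the paper}
In \S\ref{sec:background} we state the results that we import. Section \ref{sec:even} proves Theorem \ref{thm:rec} and Theorem \ref{thm:main}(1). Section \ref{sec:flag} studies flags of six points and proves Theorem \ref{thm:links}. Section \ref{sec:knots} proves Theorem \ref{thm:main}(2), and \S\ref{sec:catalan} proves Theorem \ref{thm:negative}. These four sections can be read independently. We list what remains open in \S\ref{sec:questions}.

\section{Background}\label{sec:background}

\subsection{Soergel bimodules and symmetrizers}
We follow the conventions of \cite{Hog17}. Thus $R$ is the polynomial ring in $x_1,\dots,x_n$, the monoidal unit is $\one=R$, and $q=Q^2$, $t=T^2Q^{-2}$. We identify a braid with its Rouquier complex and omit the symbol $\otimes$. The generators are $\sigma_i=(B_i\to R(1))$ and $\sigma_i^{-1}=(R(-1)\to B_i)$, with $B_i$ in homological degree zero. The part of $\HHH(Z)$ in Hochschild degree zero is $\HHH^0(Z)$, the homology of $\Hom(R,Z)$.

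We write $Z\simeq(Z''\to Z')$ when there is a distinguished triangle $Z'\to Z\to Z''$. If $\HHH(Z')$ and $\HHH(Z'')$ are even and torsion free, then the long exact sequence splits. So $\HHH(Z)$ has the same properties, and the Poincar\'e series add.

Let $\FT_{[i,j]}$ be the full twist on strands $i,\dots,j$, and set $L_k=\FT_k\FT_{k-1}^{-1}$ and $L_i'=\FT_{[i,n]}\FT_{[i+1,n]}^{-1}$. Write $\beta^{\rev}$ for the braid $\beta$ read backwards. Then $L_n=XX^{\rev}$ and $L_1'=X^{\rev}X$.

We use the complexes $\KB_l$ of \cite{Hog18} and their diagrammatic calculus \cite[\S2.2]{Hog17}. A box $\KB_l$ slides over and under other strands, $\KB_1=\Cone(x_1)$, and
\begin{align}
\beta\KB_l&\simeq t^{e(\beta)/2}\KB_l\simeq\KB_l\beta&&(\beta\in\Br_l),\label{eq:absorb}\\
\KB_lL_{l+1}&\simeq(\KB_{l+1}\to q\KB_l),\label{eq:tri}\\
\HHH(\beta)&\cong\Z[x]\otimes\HHH(\KB_1\beta)&&(\beta\in\Br_n).\label{eq:red}
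\end{align}
Here $e(\beta)$ is the exponent sum and $x$ has degree $q$. The left--right reflection of \eqref{eq:tri} also holds. In \eqref{eq:red} the box may sit on any strand, and $\HHH(\KB_1\beta)$ is the \emph{reduced} homology.

For $v\in\{0,\dots,m\}^n$ let $u$ be the increasing rearrangement of $v$. Let $\gamma_v$ be the positive lift of the shortest permutation taking $u$ to $v$, let $l=\ell_m(v)$, and set
\[
\CB_v=\gamma_v\,\KB_l\,(L_1')^{u_1}\cdots(L_n')^{u_n}\,\gamma_v^{\rev}.
\]

\begin{theorem}[{\cite[\S3.4]{Hog17}}]\label{thm:hog}
The homologies $\HHH(\CB_v)$ and $\HHH(\XB\CB_v)$ are even and torsion free, with Poincar\'e series $f_v$ and $g_v$ respectively.
\end{theorem}

\subsection{$y$-ification}
Here, and in \S\S\ref{sec:flag}--\ref{sec:knots}, the coefficients are $\C$. Grade $S$ by $\deg x_i=q$ and $\deg y_i=t$, and let $\mg\subset S$ be the ideal of the origin. Put $p_i=(x_i,y_i)$. For monomials $\phi_1,\dots,\phi_k$ in two variables let $[\phi_1,\dots,\phi_k]=\det(\phi_i(p_j))_{i,j\le k}$. These determinants generate an ideal $J_k\subset S$.

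Gorsky and Hogancamp deform the Rouquier complex of $\beta$ to a curved complex $\beta^y$, compatibly with tensor products. For a pure braid, $C(\beta)=\Hom(\one^y,\beta^y)$ is the $S$-module $\Hom(R,\beta)\otimes\C[\yy]$ with a differential of the form $d+\sum y_ih_i$. It is free of finite rank, because $\Hom(R,B)$ is free over $R$ for every Soergel bimodule $B$. Its homology is denoted $\HY^0(\beta)$. We need the following facts \cite[Theorems 1.1, 1.5, 1.14, 1.17 and Corollary 1.6]{GH22}.
\begin{enumerate}
\item[(Y1)] Conjugating $\beta$ only permutes the variables in $\HY^0(\beta)$. Changing a crossing between strands $i$ and $j$ gives an isomorphism after $y_i-y_j$ is inverted.
\item[(Y2)] If $\HHH^0(\beta)$ lies in one parity, then $\HY^0(\beta)$ is free over $\C[\yy]$.
\item[(Y3)] There is a degree zero \emph{splitting map} $\Psi_k:\FT_k^y\to\one^y$ whose tensor powers identify $\HY^0(\FT_k^d)$ with $J_k^d$. Reduction modulo $\yy$ identifies $\HHH^0(\FT_k^d)$ with $J_k^d/(\yy)J_k^d$.
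\end{enumerate}
Statement (Y2) is made in \cite{GH22} for all Hochschild degrees together, but it holds in each one separately. Indeed, $C(\beta)$ is homotopy equivalent over $\C[\yy]$ to $\HHH^0(\beta)\otimes\C[\yy]$ with an odd differential.

\subsection{Cells}
The indecomposable Soergel bimodules $B_w$, $w\in S_k$, are divided into two-sided cells. These are indexed by partitions $\lambda$ of $k$, ordered by dominance. Let $\Sigma_\lambda=\prod_{(i,j)\in\lambda}q^{i-1}t^{j-1}$.

\begin{theorem}[Elias--Hogancamp {\cite[\S\S1.5--1.8]{EH18}}]\label{thm:EH}
For each $\lambda$ there is a chain map $\alpha_\lambda:\Sigma_\lambda\one\to\FT_k$ with the following property. If $w$ is in cell $\lambda$, then $\Cone(\alpha_\lambda)B_w$ is homotopy equivalent to a bounded complex built from shifts of bimodules in cells strictly below $\lambda$.
\end{theorem}

This theorem is used only in \S\ref{sec:knots}.

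\section{Some even complexes and their homology}\label{sec:even}

Fix $n,b,c,m,\theta$ as in Theorem \ref{thm:rec}, and let $\Omega=\FT_{n-1}^b\FT_n^c=L_n^{-b}\FT_n^m$. We work on the last three strands. Put
\[
r=\sigma_{n-2},\qquad s=\sigma_{n-1},\qquad \Theta=s^2\cdot rs^2r=\FT_{[n-2,n]}.
\]
Let $K_l$ be a copy of $\KB_l$ on the last $l$ strands, and let $K_2'$ be a copy of $\KB_2$ on strands $n-2,n-1$. Define $\TC(Z)=\HHH(\XB Z\Omega)$ in the \emph{knot case}. In the \emph{link case}, where $b=0$, define $\TC(Z)=\HHH(Z\Omega)$.

\subsection{The complexes}

\begin{lemma}\label{lem:base}
The groups $\TC(K_1)$, $\TC(K_2)$, $\TC(r^{-1}K_2r^{-1})$ and $\TC(K_3)$ are even and torsion free, with series $G_1$, $G_2$, $G_2'$ and $G_3$. In the link case $g$ is replaced by $f$.
\end{lemma}

\begin{proof}
Let $v=(m^{n-l},(m-1)^{l-1},c-1)$ with $1\le l\le3$. We claim that
\begin{equation}\label{eq:Cv}
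\CB_v\simeq t^{-\binom{l-1}2}\theta^{1-l}K_l\,\Omega .
\end{equation}
Let $\eta$ be the positive braid on strands $2,\dots,n$ which carries the block $2,\dots,l$ to the right end. It commutes with $L_1'$, and $L_2'\cdots L_l'=\FT_{[2,l]}\,\eta^{\rev}\eta$. Also $(L_1')^{-b-1}X^{\rev}=X^{-1}L_n^{-b}$. If $b\ge1$ then $\gamma_v=X\eta$, and so
\[
\CB_v\simeq X\eta\,\KB_l\,(L_1')^{-b-1}(L_2'\cdots L_l')^{-1}\,\eta^{\rev}X^{\rev}\,\FT_n^m
\simeq X\eta\,\KB_l\,\FT_{[2,l]}^{-1}\,(X\eta)^{-1}\,\Omega .
\]
The braid $X\eta$ is an element of $\Br_l$ followed by the braid carrying the first $l$ strands to the right end. Hence \eqref{eq:Cv} follows by sliding the box and applying \eqref{eq:absorb}.

If $b=0$, then $\gamma_v=X\eta(\sigma_{l-1}\cdots\sigma_1)^{-1}$. The $2(l-1)$ extra negative crossings commute with $L_1'\cdots L_l'$ and are absorbed by $\KB_l$. They contribute $t^{1-l}$, which proves \eqref{eq:Cv}.

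Now take $l=2$ and let $v'=(m^{n-3},m-1,m,c-1)$. Then $\gamma_v=r\gamma_{v'}$, and $r$ commutes with $\Omega$. Therefore $\CB_{v'}\simeq\theta^{-1}r^{-1}K_2r^{-1}\Omega$. The lemma follows from Theorem \ref{thm:hog}.
\end{proof}

\subsection{Relations}

\begin{lemma}\label{lem:rels}
We have $\TC(K_2'\Theta^j)\cong\TC(K_2\Theta^j)$ and $\TC(rK_2r\Theta^{-1})\cong t^{-1}\TC(r^{-1}K_2r^{-1})$.
\end{lemma}

\begin{proof}
Sliding gives $rK_2r^{-1}\simeq s^{-1}K_2's$ and $K_2'\simeq s^{-1}r^{-1}K_2rs$. Together with \eqref{eq:absorb} these yield
\begin{equation}\label{eq:slide}
rK_2r\Theta^{-1}\simeq t^{-1}rK_2r^{-1}s^{-2}\simeq t^{-1}s^{-1}K_2's^{-1}\simeq t^{-1}s^{-2}r^{-1}K_2r .
\end{equation}
In the link case, $\TC$ is invariant under conjugation by the half twist on the last three strands. This conjugation exchanges $r$ with $s$ and $K_2$ with $K_2'$. So both claims follow, using the third expression in \eqref{eq:slide}.

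In the knot case, $r$ and $K_2'$ commute with $\Omega$, while $rX=Xs$ and $K_2'X\simeq XK_2$. Cyclic invariance of $\HHH$ then gives $\TC(Zr)\cong\TC(sZ)$ and $\TC(ZK_2')\cong\TC(K_2Z)$ for every $Z$. The second rule proves the first claim. The first rule, applied twice to the last expression in \eqref{eq:slide}, proves the second claim.
\end{proof}

\subsection{The homologies}

\begin{proof}[Proof of Theorem \ref{thm:rec}]
We first show that the homology in question is $\TC(s^{2i}\Theta^j)$. In the link case, conjugate by the half twist on $n$ strands. In the knot case the braid is conjugate to
\[
\Omega X\FT_2^i\FT_3^j=X(L_1')^{-b}\FT_n^m\FT_2^i\FT_3^j .
\]
Rotation through $180^\circ$ is the anti-automorphism $\sigma_k\mapsto\sigma_{n-k}$. It lifts to Soergel bimodules, by reversing the variables and exchanging the left and right actions, and it preserves $\HHH$. It fixes $X$ and sends $L_1'$ to $L_n$. So it takes our braid to $s^{2i}\Theta^j\Omega X$, as required.

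By \eqref{eq:red} it now suffices to prove that
\[
\TC(K_2\Theta^j),\qquad \TC(rK_2r\Theta^j),\qquad \TC(K_1s^{2i}\Theta^j)
\]
are even and torsion free, with series $\kappa_j$, $A_j$ and $P_{i,j}$. We use induction. The initial cases are Lemmas \ref{lem:base} and \ref{lem:rels}.

By \eqref{eq:absorb} and \eqref{eq:tri} we have $K_2\Theta\simeq t(K_3\to qK_2)$ and $K_3\Theta\simeq t^3K_3$. Applying these to $(K_2\Theta)\Theta^{j-1}$ and to $r(K_2\Theta)r\Theta^{j-1}$ gives \eqref{eq:R1}. Next, \eqref{eq:tri} gives
\begin{align*}
K_1\Theta&\simeq(K_2\,rs^2r\to qK_1\,rs^2r),\\
K_2\,rs^2r&\simeq(K_3\to qK_2),\\
K_1\,rs^2r&\simeq(rK_2r\to qK_1r^2).
\end{align*}
Multiply these by $\Theta^{j-1}$. In $\TC(K_1r^2\Theta^{j-1})$ we may move the box to strand $n-1$, by \eqref{eq:red}. Then \eqref{eq:tri} replaces it by $\TC(K_2'\Theta^{j-1})$ and $q\TC(K_1\Theta^{j-1})$. With Lemma \ref{lem:rels}, the terms add up to \eqref{eq:R2}. Finally, $K_1s^{2i}\simeq(t^{i-1}K_2\to qK_1s^{2i-2})$ gives \eqref{eq:R3}.
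\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
If $m_n=0$, a Markov move removes the last strand. We may therefore assume that $m_n\ge1$, or that $n\le2$, which is a case of Theorem \ref{thm:hog}. For $n=3,4,5$ apply Theorem \ref{thm:rec} with $(i,j,b,c)$ equal to $(m_2,0,0,m_3)$, $(m_2,m_3,0,m_4)$ and $(m_2,m_3,m_4,m_5)$ respectively.
\end{proof}

\section{Flags of six points}\label{sec:flag}

\subsection{The geometry}
Let $\FH_k$ be the reduced scheme of flags of ideals $\C[x,y]=I_0\supset I_1\supset\dots\supset I_k$ with $I_j$ of colength $j$. The supports $p_j$ of the quotients $I_{j-1}/I_j$ define a projective map $\pi:\FH_k\to(\C^2)^k$. Let $\FH_k^0=\pi^{-1}(0)$, and let $\mg_0=(x,y)$. Let $\mathcal U\subset(\C^2)^6$ be the open set where at most one pair of points coincides.

\begin{lemma}\label{lem:flag}
The variety $\FH_6$ is irreducible of dimension $12$. The complement of $\pi^{-1}(\mathcal U)$ has dimension at most $10$. The fiber $\FH_6^0$ has dimension at least $6$.
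\end{lemma}

\begin{proof}
The fiber of $\FH^0_{k+1}\to\FH^0_k$ is the space of hyperplanes in $I_k/\mg_0I_k$. By the Hilbert--Burch theorem, an ideal with $g$ minimal generators lies in $\mg_0^{g-1}$, so its colength is at least $\binom g2$. Thus the fiber has dimension $1$ for $k=1,2$, and at most $2$ for $k=3,4,5$. It follows that $\dim\FH_2^0=1$ and $\dim\FH_k^0\le2k-4$ for $3\le k\le6$.

Consider the configurations in which the points coincide in given groups of sizes $k_1,k_2,\dots$. Their preimage has dimension $\sum_i(2+\dim\FH^0_{k_i})$. This is $12$ for distinct points, $11$ for a single coincident pair, and at most $10$ otherwise.

On the other hand, the universal ideal on $\Hilb^k(\C^2)\times\C^2$ is locally the cokernel of a map $\OC^e\to\OC^{e+1}$, again by Hilbert--Burch. Hence $\FH_{k+1}$ is locally cut out by $e$ equations in $\FH_k\times\C^2\times\PP^e$. By induction, every component of $\FH_k$ has dimension at least $2k$. This proves the first two statements.

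For the last statement, consider the flags with $I_3=\mg_0^2$ and $I_5\supset\mg_0^3$. The ideal $I_2$ moves in $\PP^1$. The pair $I_4\supset I_5$ moves in the three-dimensional flag variety of $\mg_0^2/\mg_0^3$. The ideal $I_5$ is generated by one quadric and two cubics, so $I_6$ moves in $\PP^2$. The total dimension is $1+3+2=6$.
\end{proof}

\begin{proposition}\label{prop:tor}
Let $n=6$. There is $N_0$ such that $\Tor_1^{\C[\yy]}(\JC_\mm,\C)\ne0$ whenever all $m_k\ge N_0$.
\end{proposition}

\begin{proof}
Let $\mathcal X$ be the normalization of $\FH_6$. Let $\mathcal L_k$ be the line bundle $\det(\C[x,y]/I_k)$ on $\mathcal X$, and put $\mathcal L^\mm=\bigotimes_k\mathcal L_k^{m_k}$. Evaluation at $p_1,\dots,p_k$ identifies $\mathcal L_k$ with the ideal sheaf $J_k\OC_{\mathcal X}$.

Over $\mathcal U$, the map $\mathcal X\to(\C^2)^6$ is the blowup of the diagonals $p_i=p_j$. If $E_{ij}$ are the exceptional divisors, then there $\mathcal L_k=\OC(-\sum_{i<j\le k}E_{ij})$. By Lemma \ref{lem:flag} and normality, sections extend from the preimage of $\mathcal U$ to all of $\mathcal X$. The powers of $\pg_{ij}$ are primary, so we obtain
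\begin{equation}\label{eq:sections}
H^0(\mathcal X,\mathcal L^\mm)=\JC_\mm .
\end{equation}

The locus $\yy=0$ in $\mathcal X$ has dimension at least $7$, since we may translate $\FH_6^0$ along the $x$-axis. As $\dim\mathcal X=12$, the six functions $y_i$ do not form a regular sequence at all points of this locus. So the first homology sheaf $\mathcal H_1$ of their Koszul complex is nonzero.

The determinant line bundle on $\Hilb^k(\C^2)$ embeds it in a projective space over $\mathrm{Sym}^k\C^2$ \cite{Hai01}. Hence the $\mathcal L_k$ define a finite map from $\mathcal X$ to a product of projective spaces over $\operatorname{Spec}S$. By Serre's theorem, any given coherent sheaf becomes acyclic and globally generated after twisting by $\mathcal L^\mm$, once all $m_k$ are large. Apply this to the terms, cycles, boundaries and homology sheaves of the Koszul complex. With \eqref{eq:sections} we find
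\[
\Tor_1^{\C[\yy]}(\JC_\mm,\C)=H^0(\mathcal X,\mathcal H_1\otimes\mathcal L^\mm)\neq0.\qedhere
\]
\end{proof}

\subsection{Consequences}
The next lemma is the familiar reduction to codimension one, used in this setting in \cite{GKM04,Kiv20,GH22,Tur23}.

\begin{lemma}\label{lem:rigid}
If $\HY^0(\beta_\mm)$ is free over $\C[\yy]$, then it is isomorphic to $\JC_\mm$ as an $S$-module.
\end{lemma}

\begin{proof}
Write $H=\HY^0(\beta_\mm)$, $\delta=\prod_{i<j}(y_i-y_j)$ and $\delta_{ij}=\delta/(y_i-y_j)$. Fix $i<j$. By changing crossings between pairs other than $\{i,j\}$, we can pull all the remaining strands to the front and straighten them. The result is conjugate to $\sigma_1^{2d_j}$. So (Y1) and (Y3) give isomorphisms
\[
\varphi_{ij}:H[\delta_{ij}^{-1}]\to\pg_{ij}^{\,d_j}[\delta_{ij}^{-1}].
\]
Each of them induces an isomorphism $H[\delta^{-1}]\to S[\delta^{-1}]$. Fix one such isomorphism $\varphi$. Then $\varphi/\varphi_{ij}$ is a unit of $S[\delta^{-1}]$, that is, a scalar times a Laurent monomial in the factors of $\delta$. After multiplying $\varphi$ by a suitable Laurent monomial, we may assume that for every pair $i<j$ the ratio $\varphi/\varphi_{ij}$ does not involve $y_i-y_j$. Then $\varphi(H[\delta_{ij}^{-1}])=\pg_{ij}^{\,d_j}[\delta_{ij}^{-1}]$ for all $i<j$.

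Since $H$ is free over $\C[\yy]$, it equals $\bigcap H[\delta_{ij}^{-1}]$. Therefore $\varphi(H)=\bigcap\pg_{ij}^{\,d_j}[\delta_{ij}^{-1}]$. This intersection lies in $\bigcap S[\delta_{ij}^{-1}]=S$. It equals $\JC_\mm$, because $\pg_{ij}^{\,d_j}$ is primary and $\delta_{ij}\notin\pg_{ij}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:links}]
(1) Let $S'$ be obtained from $S$ by inverting $x_i-x_j$ for all $i<j$ with $j>6$. It is faithfully flat over the polynomial ring of the first six points. The ideal $\JC_\mm S'$ is extended from the six-point ideal $\JC_{(m_2,\dots,m_5,d_6)}$. By Proposition \ref{prop:tor}, the module $\Tor_1^{\C[y_1,\dots,y_6]}(\JC_\mm,\C)$ is nonzero, and (1) follows.

(2) Otherwise (Y2) and Lemma \ref{lem:rigid} would make $\JC_\mm$ free over $\C[\yy]$.

(3) Equivariant formality means that the equivariant Borel--Moore homology $H_*^{T}(\Sp_\mm)$ is free over $H_T^*(\mathrm{pt})=\C[\yy]$. Turner \cite[Theorem 3.1]{Tur23}, building on \cite{GKM04,Kiv20}, proves that in this case
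\[
H_*^T(\Sp_\mm)\cong\JC_\mm[x_1^{-1},\dots,x_n^{-1}].
\]
The ideal $\JC_\mm$ is invariant under simultaneous translation of the $x_i$. So the support of the nonzero module in (1) is invariant too, and it meets the set $x_1\cdots x_n\ne0$. Thus the right side is not flat over $\C[\yy]$, and $\Sp_\mm$ is not equivariantly formal. Either evenness or purity would force the spectral sequence from $H_*(\Sp_\mm)\otimes\C[\yy]$ to $H^T_*(\Sp_\mm)$ to degenerate, and would therefore imply equivariant formality.
\end{proof}

\section{Knots on six strands}\label{sec:knots}

In this section $n=6$. For a bounded complex $Z$ of Soergel bimodules, let $V(Z)$ be the homology of $\Hom(R,Z)\otimes_R\C$. We show that $\dim V(\beta_\mm)$ grows at least like $N^6$, and we then pass to knots. The symbol $O(1)$ denotes a quantity bounded independently of $N$ and $\mm$.

\subsection{Degree bounds}
Define the \emph{total degree} of $Q^iT^j$ to be $i/2+j$. Both $q$ and $t$ have total degree $1$, so on $S$ this is the degree of polynomials. Write $Z\ge e$ if $Z$ is homotopy equivalent to a complex built from objects $Q^iT^jB_w$ with $i/2+j\ge e$. This condition is preserved by extensions. If $Z\ge e$ and $Z'\ge e'$, then $ZZ'\ge e+e'-O(1)$, and $V(Z)$ lies in total degrees at least $e-O(1)$.

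The least total degree of $\Sigma_\lambda$, over partitions of $k=2,\dots,6$, is $o_k=1,2,4,6,8$ respectively. For $k=6$ it is attained only by $\lambda_0=(3,2,1)$, with $\Sigma_{\lambda_0}=q^4t^4$. Correspondingly, the part of $J_6$ of total degree at most $8$ is spanned by
\[
\Delta=[1,x,y,x^2,xy,y^2].
\]
Let $\alpha=\alpha_{\lambda_0}$ and $D=\Cone(\alpha)$.

\begin{lemma}\label{lem:degree}
We have $\FT_k^N\ge o_kN-O(1)$ for $k\le6$, and $\FT_6^ND\ge9N-O(1)$.
\end{lemma}

\begin{proof}
Let $w$ be in cell $\lambda$. By Theorem \ref{thm:EH},
\begin{equation}\label{eq:cell}
\FT_k^NB_w\simeq\bigl(\FT_k^{N-1}Z_w\to\Sigma_\lambda\FT_k^{N-1}B_w\bigr),
\end{equation}
where $Z_w$ is a fixed bounded complex in lower cells. Iterating \eqref{eq:cell} and inducting on the cell, we get
\begin{equation}\label{eq:cellbound}
\FT_k^NB_w\ge N\min_{\mu\le\lambda}\deg\Sigma_\mu-O(1).
\end{equation}
The case $B_w=\one$ is the first claim.

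Next we show that $D$ commutes with $\FT_6$. By (Y3), the homotopy classes of maps $q^4t^4\one\to\FT_6$ form a line. Since $\FT_6$ is invertible, tensoring with it on either side identifies this line with the classes of maps $q^4t^4\FT_6\to\FT_6^2$. So $\alpha\otimes\mathrm{id}$ and $\mathrm{id}\otimes\alpha$ agree up to a nonzero scalar, and $D\,\FT_6\simeq\FT_6D$.

We now prove $D\,\FT_6^NB_w\ge9N-O(1)$ by induction on the cell $\lambda$ of $w$. If $\lambda\ne\lambda_0$, then $\deg\Sigma_\lambda\ge9$, and we iterate \eqref{eq:cell} tensored on the left with $D$. If $\lambda=\lambda_0$, then $D\,\FT_6^NB_w\simeq\FT_6^NZ_w$ with $Z_w$ in cells below $\lambda_0$, and \eqref{eq:cellbound} applies. Taking $B_w=\one$ gives the second claim.
\end{proof}

\subsection{The splitting map}
Put $\nu(\mm)=m_2+2m_3+4m_4+6m_5+9m_6$. Let $\ag_e\subset S$ be the ideal spanned by the products $\Delta^ih$ with $h$ homogeneous and $9i+\deg h\ge e$. Then
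\[
\mg^e\subset\ag_e,\qquad \mg\ag_e\subset\ag_{e+1},\qquad \Delta\ag_e\subset\ag_{e+9}.
\]
The tensor product of the maps $\Psi_k$ induces a chain map $\Psi_\mm:C(\beta_\mm)\to S$. By (Y3), the image of $\Psi_\mm$ on homology contains $\prod_kJ_k^{m_k}$.

Recall that Gaussian elimination splits a finite rank free differential graded $S$-module $C$ into a contractible summand and a \emph{minimal} summand. The latter is freely generated by a copy of the homology of $C/\mg C$. For $C(\beta)$ this homology is $V(\beta)$.

\begin{lemma}\label{lem:model}
There is an integer $c_0\ge0$ with the following property. For every $\mm$ there is a finite rank free differential graded $S$-module $M_\mm\simeq C(\beta_\mm)$, and a map $\psi_\mm:M_\mm\to S$ homotopic to $\Psi_\mm$, whose image lies in $\ag_{\nu(\mm)-c_0}$.
\end{lemma}

\begin{proof}
For $m_6\ge1$ let $\mm'$ be obtained from $\mm$ by lowering $m_6$ by one. By Lemma \ref{lem:degree} we can choose $c_0$ so that $V(\beta_\mm)$, when $m_6=0$, and $V(\beta_{\mm'}D)$, when $m_6\ge1$, lie in total degrees at least $\nu(\mm)-c_0$.

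We induct on $m_6$. If $m_6=0$, let $M_\mm$ be the minimal summand of $C(\beta_\mm)$. Its generators map into $\mg^{\nu(\mm)-c_0}$ for degree reasons.

Suppose $m_6\ge1$. By (Y3) the class of $\alpha$ lifts to a map $\tilde\alpha:q^4t^4\one^y\to\FT_6^y$. The composite $\Psi_6\tilde\alpha$ is an element of $J_6$ of degree $8$, so it equals $\xi\Delta$ for a scalar $\xi$. Tensoring with $\tilde\alpha$ gives a map
\[
\iota:q^4t^4C(\beta_{\mm'})\to C(\beta_\mm),\qquad \Psi_\mm\iota=\xi\Delta\,\Psi_{\mm'} .
\]
The minimal summand $E$ of $\Cone(\iota)$ is generated by $V(\beta_{\mm'}D)$. Thus $C(\beta_\mm)$ is homotopy equivalent to $M_\mm=q^4t^4M_{\mm'}\oplus E$, with a triangular differential for which the first summand is a subcomplex.

On this subcomplex $\Psi_\mm$ is homotopic to $\xi\Delta\psi_{\mm'}$. Extend the homotopy by zero on $E$. We obtain a chain map $\psi_\mm$, homotopic to $\Psi_\mm$, which equals $\xi\Delta\psi_{\mm'}$ on the subcomplex. It sends the subcomplex into $\Delta\ag_{\nu(\mm')-c_0}\subset\ag_{\nu(\mm)-c_0}$. It sends $E$ into $\mg^{\nu(\mm)-c_0}$ for degree reasons.
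\end{proof}

\subsection{Six points on a conic}
Let $U_2,\dots,U_6$ be the spans of the determinants of the forms
\[
[1,\phi_1],\quad[1,x,y],\quad[1,x,y,\phi_2],\quad[1,x,y,\phi_2,\phi_2'],\quad[1,x,y,\phi_2,\phi_2',\phi_3],
\]
where a subscript gives the degree of a monomial. Then $U_k\subset J_k$ is a $\GL_2$-stable subspace. Its degree is $o_k$ for $k\le5$, and $9$ for $k=6$. Let $\Gamma$ be the irreducible family of configurations $p_i=g\cdot(u_i,u_i^{-1})$, with $g\in\GL_2$ and $u_1,\dots,u_6\in\C^\times$ distinct. These points lie on a conic, so $\Delta$ vanishes on $\Gamma$.

\begin{lemma}\label{lem:conic}
If $e_2,\dots,e_6\ge e$, the restriction of $U_2^{e_2}\cdots U_6^{e_6}$ to $\Gamma$ has dimension at least $\binom{e+5}5$.
\end{lemma}

\begin{proof}
At $g=1$ the determinants
\[
[1,x],\quad [1,x,y],\quad [1,x,y,x^2],\quad [1,x,y,x^2,y^2],\quad [1,x,y,x^2,y^2,x^3]
\]
are Vandermonde determinants times units. Hence the $U_k$ define a $\GL_2$-equivariant map $\Gamma\to\prod_k\PP(U_k^*)$. It suffices to show that its image has dimension at least $5$. Indeed, under the Segre embedding such an image has Hilbert function at least $\binom{e+5}5$ in degree $e$, and multiplying by further nonzero functions on $\Gamma$ does not lower dimensions.

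The component in $\PP(U_5^*)\cong\PP^2$ records the leading form of the conic. It equals $xy$ when $g=1$, and the orbit of this point has dimension $2$. Still at $g=1$, the ratios
\[
\frac{[1,y]}{[1,x]},\qquad\frac{[1,x,y,y^2]}{[1,x,y,x^2]},\qquad\frac{[1,x,y,x^2,y^2,y^3]}{[1,x,y,x^2,y^2,x^3]}
\]
are, up to sign, the inverses of $u_1u_2$, $u_1\cdots u_4$ and $u_1\cdots u_6$. These are algebraically independent. So the fiber of the image over $xy$ has dimension at least $3$, and equivariance finishes the proof.
\end{proof}

\begin{proposition}\label{prop:growth}
There is $\epsilon_0>0$ such that $\dim V(\beta_\mm)\ge\epsilon_0N^6$ for $\mm=(N,\dots,N)$ and all $N$.
\end{proposition}

\begin{proof}
Write $\nu=\nu(\mm)$, and let $\mathfrak b\subset S$ be the image under $\psi_\mm$ of the minimal summand of $M_\mm$. This ideal is generated by $\dim V(\beta_\mm)$ elements. Homotopic maps to $S$ agree on cycles, so
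\[
J_2^N\cdots J_6^N\subset\mathfrak b\subset\ag_{\nu-c_0}.
\]
In particular $\mg^{c_0+1}\mathfrak b\subset\ag_{\nu+1}$. The image $\bar{\mathfrak b}$ of $\mathfrak b$ in $S/\ag_{\nu+1}$ therefore satisfies
\[
\dim\bar{\mathfrak b}\le\dim V(\beta_\mm)\cdot\dim(S/\mg^{c_0+1}).
\]

For $0\le j\le N$, the ideal $\mathfrak b$ contains $\Delta^jU_2^NU_3^NU_4^NU_5^NU_6^{N-j}$, which has degree $\nu-j$. A product $\Delta^ih$ of this degree with $9i+\deg h\ge\nu+1$ must have $i\ge j+1$. So every element of $\ag_{\nu+1}$ of degree $\nu-j$ is divisible by $\Delta^{j+1}$. Since $\Delta$ vanishes on $\Gamma$, Lemma \ref{lem:conic} gives
\[
\dim\bar{\mathfrak b}\ge\sum_{j=0}^N\binom{N-j+5}5=\binom{N+6}6 .\qedhere
\]
\end{proof}

\subsection{From links to knots}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Let $\mm=(N,\dots,N)$. The identity of $B_i$ defines a chain map $\sigma_i\to\sigma_i^{-1}$. Its cone is, up to shift, homotopy equivalent to the cone of $x_i-x_{i+1}$ acting on $\one$. The tensor product of these five cones with $\KB_1$ is the Koszul resolution of $\C$ over $R$. Hence
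\[
\dim V(\beta_\mm)\le\sum_{\varepsilon\in\{\pm1\}^5}\dim\HHH^0(\KB_1\,\sigma_5^{\varepsilon_5}\cdots\sigma_1^{\varepsilon_1}\beta_\mm).
\]
Each term is finite. Indeed, the closure is a knot, so all the $x_i$ act in the same way on homology, and $x_1$ acts by zero.

We have $\sigma_i^{-1}=L_i\sigma_iL_{i+1}^{-1}$. Moreover $L_i$ commutes with $\sigma_j$ for $j>i$, and $L_{i+1}$ commutes with $\sigma_j$ for $j<i$. So $\sigma_5^{\varepsilon_5}\cdots\sigma_1^{\varepsilon_1}\beta_\mm$ is conjugate to
\[
X\beta_\mm\prod_{\varepsilon_i=-1}\FT_{i-1}^{-1}\FT_i^2\FT_{i+1}^{-1}=X\beta_{\mm''},\qquad|m''_k-N|\le2 ,
\]
where $\FT_0=\FT_1=1$. By \eqref{eq:red} and Proposition \ref{prop:growth}, one of these knots satisfies
\[
\dim\HHH^0(\KB_1X\beta_{\mm''})\ge\epsilon_0N^6/32 .
\]

It remains to show that the Euler characteristic is $O(N^5)$. Let $\tau$ be the $\Z[Q^{\pm1}]$-linear function on the Hecke algebra which sends $[B]$ to the graded rank of $\Hom(R,B)$ over $R$. Up to a unit, the graded Euler characteristic of $\HHH^0(\KB_1X\beta_{\mm''})$ is the Laurent polynomial
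\[
\chi(Q)=(1-Q^2)^{-5}\,\tau([X\beta_{\mm''}]).
\]
At $Q=1$ the Hecke algebra becomes $\Z[S_6]$, so $[\FT_k]=1+(Q-1)z_k$ for some element $z_k$ of the Hecke algebra. By the binomial theorem, the coefficient of $(Q-1)^5$ in the Taylor expansion of $\tau([X\beta_{\mm''}])$ is a polynomial of degree at most $5$ in $\mm''$. Thus $\chi(1)=O(N^5)$. The even and odd parts differ in dimension by $|\chi(1)|$, so for large $N$ each has dimension at least $\epsilon_0N^6/100$.
\end{proof}

\section{Generalized Catalan numbers}\label{sec:catalan}

For a standard Young tableau $\mathsf T$ with $n$ boxes, let $z_j=q^{\mathrm{col}-1}t^{\mathrm{row}-1}$ be the weight of the box labelled $j$. Put $\omega(z)=\frac{(1-z)(1-qtz)}{(1-qz)(1-tz)}$. Following \cite{GHSR20}, define
\[
F(d_2,\dots,d_n)=\sum_{\mathsf T}\prod_{j=2}^nz_j^{d_j}w_j,\qquad
w_j=\frac{\prod_{i<j}\omega(z_i/z_j)}{(1-z_j^{-1})(1-qtz_{j-1}/z_j)},
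\]
where factors that vanish are omitted. For $d_j\ge0$ this is a polynomial in $q,t$ \cite{GHSR20}. The product in $w_j$ telescopes to
\begin{equation}\label{eq:corners}
w_j=\prod_{\rho\ne z_{j-1}}(1-qt\rho/z_j)\Big/\prod_{\rho'\ne z_j}(1-\rho'/z_j).
\end{equation}
Here $\rho$ and $\rho'$ run over the weights of the removable and the addable corners of the shape formed by the first $j-1$ boxes.

\begin{proof}[Proof of Theorem \ref{thm:negative}]
Here $n=7$ and $d_j=(8-j)N$. The denominator of \eqref{eq:corners} has one more factor than the numerator. Put $q=e^h$ and $t=e^{\sqrt2h}$. Then each $w_j$ has a simple pole at $h=0$. Taking the constant term in $h$, we see that the sum of all the coefficients of $F$ is a polynomial of degree at most $6$ in $N$.

Now replace $(q,t)$ by $(uq,ut)$ and expand in $u$. The order of $w_j$ in $u$ does not depend on $N$. The order of $\prod z_j^{d_j}$ is $N\sum_{k=2}^7\sum_{j\le k}\deg z_j$. It is smallest exactly when the degrees of $z_2,\dots,z_7$ are $1,1,2,2,2,3$, and for any other tableau it is larger by at least $N$.

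For the minimizing tableaux, every removable corner has $\deg\rho\ge\deg z_j-1$, so the numerator of \eqref{eq:corners} tends to $1$ as $u\to0$. Every addable corner has $\deg\rho'\ge\deg z_j$. Equality holds precisely for the unfilled boxes on the antidiagonal of $z_j$, and only these contribute to the limit. By the Weyl character formula, for large $N$ the homogeneous part of $F$ of lowest degree is
\[
s_{(6N,5N)}(q,t)\cdot s_{(4N,3N,2N)}(q^2,qt,t^2)\cdot h_N(q^3,q^2t,qt^2,t^3).
\]
Its coefficients sum to $(N+1)^4\binom{N+3}3\ge N^7/6$. For large $N$ this exceeds the sum of all the coefficients of $F$, so some coefficient is negative.
\end{proof}

\section{Questions}\label{sec:questions}

For the knots $X\beta_\mm$, the threshold in Theorem \ref{thm:main} is exact. For the pure braids $\beta_\mm$, evenness holds for $n\le4$ and fails for $n\ge6$, but for $n=5$ we prove it only when $m_4=0$. We have not shown that the series of Theorem \ref{thm:rec} equal the tableau sums of \cite{GNR21}, and we have not made $N_0$ or the other thresholds explicit.

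The algebraic links of Theorem \ref{thm:links} have at least six components, and we do not know whether an algebraic \emph{knot} can have odd homology. Our results do not by themselves refute the conjecture of Oblomkov, Rasmussen and Shende \cite{ORS18}. They show that it can hold only if some punctual Hilbert scheme of the curve $\det(w-\gamma_\mm)=0$ has a weight polynomial with a term of odd degree.

\end{document}
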